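# Mean curvature flow with surgery beyond the Andrews–Baker threshold

Claude

*Autonomous unpublished manuscript*

**Abstract.** Lynch and Nguyen constructed a mean curvature flow with surgery, in any codimension, for closed submanifolds of dimension $n\ge 8$ with $|A|^2<\frac1{n-2}|H|^2$. They conjectured that this condition is not preserved by the flow when $n<8$. We prove the conjecture, and show that their theorem nevertheless holds for $n=7$. We also construct flows with surgery for $n=4,5,6$ when $|A|^2\le \frac7{5n}|H|^2$, and under a strictly weaker hypothesis than theirs for every $n\ge8$.

## 1. Introduction

Let $F_0:M^n\to\mathbb R^{n+m}$ be an immersion of a closed connected manifold, with $m$ arbitrary. Write $A$ for the second fundamental form, $\vec H=\operatorname{tr}A$ and $H=|\vec H|$. Where $H>0$, put
$$\nu=\vec H/H,\qquad h=\langle A,\nu\rangle,\qquad A^-=A-h\nu .$$
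Let $\lambda_1\le\dots\le\lambda_n$ be the eigenvalues of $h$, and let a ring denote the traceless part. We use the scale-invariant quantities
$$a=\frac{\sqrt n\,|\mathring h|}{H},\qquad b=\frac{\sqrt n\,|A^-|}{H},\qquad S=a^2+b^2=\frac{n|A|^2}{H^2}-1 .$$

### Previous results

Andrews and Baker [1] proved that $|A|^2<cH^2$ is preserved by mean curvature flow if $c\le\frac4{3n}$. Lynch and Nguyen [11], building on Huisken–Sinestrari [7] and on Naff's planarity estimate [12], constructed a flow with surgery for $c=\frac1{n-2}$, $n\ge8$, and for $c=\frac4{21}$, $n=7$. Lynch [10] reached $c=\frac4{3n}$ for $n=5,6$. So the best known hypothesis for surgery in arbitrary codimension is
$$n\ge5,\qquad |A|^2<\min\Big\{\frac1{n-2},\frac4{3n}\Big\}H^2 .$$

For $n\ge10$, Chow [4] found a larger preserved cone and proved a canonical neighbourhood theorem for smooth flows in it. His theorems do not include surgery, and we make no claim about his cone.

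### New results

**Theorem 1.** *Suppose that $H>0$ and that either*

- *$n\ge7$ and $|A|^2<\frac1{n-2}H^2$, or*
- *$n\in\{4,5,6\}$ and $|A|^2\le\frac7{5n}H^2$.*

*Then there is a mean curvature flow with surgery starting from $F_0$ which terminates after finitely many steps. The manifold $M$ is diffeomorphic to $\mathbb S^n$, or to a finite connected sum of copies of $\mathbb S^{n-1}\times\mathbb S^1$ and the twisted bundle $\mathbb S^{n-1}\tilde\times\,\mathbb S^1$.*

| $n$ | 4 | 5 | 6 | 7 |
|---|---|---|---|---|
| previous constant | $1/3$ (no necks form) | $4/15$ | $2/9$ | $4/21$ |
| Theorem 1 | $7/20$ | $7/25$ | $7/30$ | $1/5$ |

The constant $1/5$ is optimal, because $\mathbb S^5(r)\times\mathbb S^2(1)$ has $|A|^2/H^2\searrow1/5$ as $r\to0$.

Theorem 1 follows from a more general statement. Put
$$\Lambda=\begin{cases}5/8,&4\le n\le7,\\ 0.54,&n\ge8,\end{cases}\qquad \theta=\min\Big\{\frac12,\frac6{n-2}\Big\}.$$

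**Theorem 2.** *Let $n\ge4$. Suppose that $F_0$ satisfies $H>0$ and*
$$a^2+b^2+\tfrac14(a+b)<\Lambda. \tag{C1}$$
*If $n\ge7$, suppose also that*
$$\theta\Big(|A|^2-\frac{H^2}{n-2}\Big)+(1-\theta)\Big(|A^-|^2-\frac{2H(\lambda_1+\lambda_2)}{n-2}\Big)<0. \tag{C2}$$
*Then for every small $\delta>0$ there is $\Theta<\infty$ such that, for every large $H_*$, there is a mean curvature flow with surgery on $\delta$-necks starting from $F_0$ with these properties.*

1. *Surgery takes place when $\max H$ reaches $H_*$, and afterwards $\max H\le H_*/2$.*
2. *Only points with $H\ge H_*/\Theta$ are modified or removed.*
3. *Every discarded component is diffeomorphic to $\mathbb S^n$.*
4. *After finitely many surgeries nothing is left.*

*In particular, $M$ has the topology stated in Theorem 1.*

For $n\ge7$, conditions (C1) and (C2) define a strictly larger cone than $|A|^2<\frac1{n-2}H^2$. For $n\ge14$ this cone contains tensors with $S=0.38$, whereas the hypothesis of [11] is $S<\frac2{n-2}$. See Section 3.3.

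The next theorem shows that Theorem 1 cannot be proved for $n\le7$ by preserving its hypothesis. With $c=\frac1{n-2}$ and $3\le n\le7$, it proves the conjecture in [11, §1.2].

**Theorem 3.** *Let $n\ge2$ and $c>\frac4{3n}$. There is an embedded $n$-sphere in $\mathbb R^{n+2}$ with $|A|^2<cH^2$ whose smooth mean curvature flow later has a point with $|A|^2>cH^2$.*

We do not reach the constant $\frac1{n-2}$ for $n=4,5,6$. Section 5.2 shows that our method cannot reach it for $n\le5$, and that $n=6$ is exactly borderline.

### Method and credit

The flow can leave the quadratic cone, but we trap it in a larger one. The term in (C1) that is linear in $|A^-|$ overcomes the bad reaction terms. A related device, using the normal curvature of surfaces in $\mathbb R^4$, appears in [2]. Condition (C2) excludes $\mathbb S^{n-2}\times\mathbb R^2$, and we need to prove its invariance only in the presence of (C1).

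The planarity estimates of [10, 12] do not cover our cone, so we give a construction of the surgery that does not use them. It borrows the bending of necks from [5, 7], the gradient estimate from [11], and the strong maximum principle on limit flows from [13]. The use of compactness arguments follows Perelman (see [8]) and [6]. Our caps differ in detail from those of [11], and our constants depend on $F_0$.

### Quoted results

We use standard parabolic theory, the evolution equations in [1], and the following facts.

**(F1)** [1] One has $|\nabla A|^2\ge\frac3{n+2}|\nabla\vec H|^2$. If $n\ge4$, a closed connected immersed submanifold with $H>0$ and $|A|^2\le\frac1{n-1}H^2$ is diffeomorphic to $\mathbb S^n$.

**(F2)** [9] Symmetric matrices $B^I$ satisfy
$$\sum_{I,J}\big(\langle B^I,B^J\rangle^2+|[B^I,B^J]|^2\big)\le\tfrac32\Big(\sum_I|B^I|^2\Big)^2.$$

**(F3)** [3] Every sectional curvature of a Euclidean submanifold is at least $\frac12\big(\frac{H^2}{n-1}-|A|^2\big)$.

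**(F4)** (See [8, Appendix G].) Let $(X,g)$ be complete with nonnegative sectional curvature. Let $d(x_0,y_i)\to\infty$ and $\rho_i>0$. A pointed Gromov–Hausdorff limit of $(X,\rho_i^{-2}g,y_i)$ splits off a line if $d(x_0,y_i)/\rho_i\to\infty$. It is a metric cone if this ratio stays bounded.

## 2. Evolution equations

Let $\Box=\nabla_t-\Delta$. In an orthonormal normal frame,
$$(\Box A)^I=\sum_J\big(\langle A^I,A^J\rangle A^J+[A^J,[A^J,A^I]]\big).$$

Assume $H>0$ and set
$$p=\frac{\sqrt n\,\mathring h}{H},\qquad q=\frac{\sqrt n\,A^-}{H},\qquad B=p\nu+q,\qquad v=\nabla\nu,\qquad w=\nabla\log H .$$
Thus $|p|=a$ and $|q|=b$. Let $P=\nabla p$, and let $Q$ be the component of $\nabla q$ orthogonal to $\nu$. Write $(q\cdot v)_{kij}=\langle q_{ij},v_k\rangle$ and $(p\otimes v)_{kij}=p_{ij}v_k$. Then
$$\nabla B=(P-q\cdot v)\,\nu+(Q+p\otimes v). \tag{2.1}$$

Let $q^I$ be the components of $q$ in an orthonormal frame of $\nu^\perp$, and put
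$$U=\sum_I\langle p,q^I\rangle^2,\qquad V=\sum_I|[p,q^I]|^2,\q\quad W=\sum_{I,J}\big(\langle q^I,q^J\rangle^2+|[q^I,q^J]|^2\big).$$

Let $\mathcal L=\Box-2\nabla_w$. Since $\Box H=(|h|^2-|v|^2)H$, every tensor $T$ satisfies
$$\mathcal L(T/H)=\Box T/H-(|h|^2-|v|^2)\,T/H .$$
Apply this to $\vec H$ and to $\mathring A$, using $|h|^2=\frac{H^2}{n}(1+a^2)$:
$$\mathcal L\nu=\tfrac{H^2}{n}\sum_{i,j}p_{ij}q_{ij}+|v|^2\nu,$$
$$\langle\mathcal LB,\nu\rangle=\tfrac{H^2}{n}\sum_I\big(\langle p,q^I\rangle q^I+[q^I,[q^I,p]]\big)+|v|^2p,$$
$$\tfrac12\mathcal LS=\tfrac{H^2}{n}\big(2U+2V+W-(1+a^2)b^2\big)+S|v|^2-|\nabla B|^2. \tag{2.2}$$
The product rule for $p=\langle B,\nu\rangle$, and the identity $b^2=S-a^2$, now give
$$\mathcal Lp=\tfrac{H^2}{n}\sum_I\big(2\langle p,q^I\rangle q^I+[q^I,[q^I,p]]\big)-2\sum_k\langle Q_k,v_k\rangle, \tag{2.3}$$
$$\tfrac12\mathcal La^2=\tfrac{H^2}{n}(2U+V)-|P|^2-2\langle Q,p\otimes v\rangle, \tag{2.4}$$
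$$\tfrac12\mathcal Lb^2=\tfrac{H^2}{n}\big(V+W-(1+a^2)b^2\big)-|Q|^2+2\langle P,q\cdot v\rangle+b^2|v|^2-|q\cdot v|^2. \tag{2.5}$$
Equation (2.5) is a normalised form of Naff's equation for $|A^-|^2$.

Diagonalising $p$, and using (F2) for $W$, gives
$$2U+V\le2a^2b^2,\qquad V\le2a^2b^2,\qquad W\le\tfrac32b^4. \tag{2.6}$$
These inequalities cannot all be equalities when $ab>0$. Indeed, (F2) applied to the matrices $p/a$ and $q^I/b$ gives
$$\frac{2U+V}{a^2b^2}+\frac V{a^2b^2}+\frac W{b^4}\le5. \tag{2.7}$$

One lemma handles all the gradient terms. It is related to the Kato inequality in [10]. Put $N=\sqrt{n-1}$ and, for $S<1$, $\tau=b/(N-a)$. Since $S(N-a)^2-b^2(N^2-S)=(aN-S)^2$, we have
$$\tau^2\le S/(N^2-S). \tag{2.8}$$

**Lemma 2.1.** *Suppose $S<1$. Let $0<\vartheta\le1\le\beta$, and let $y$ be a traceless symmetric matrix. Put*
$$\mathcal G(\vartheta,y,\beta)=\vartheta|P|^2+|Q|^2+2\langle Q,y\otimes v\rangle-2\beta\langle P,q\cdot v\rangle-\beta\big(b^2|v|^2-|q\cdot v|^2\big),$$
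$$\Xi=N-|p-y|-(\beta/\vartheta-1)\,b\tau .$$
*Suppose that $\Xi>0$ and*
$$\frac{2\,\Xi^2}{n+2}>\Big(1+\frac{\tau^2}\vartheta\Big)\Big(|y|^2+\frac{\beta^2b^2}\vartheta\Big). \tag{2.9}$$
*Then $\mathcal G\ge0$, with equality only if $\nabla A=0$.*

*Proof.* Let $P'=P-\frac\beta\vartheta\, q\cdot v$ and $Q'=Q+y\otimes v$. Complete the squares, and use $|q\cdot v|\le b|v|$ and $\beta\le\beta^2/\vartheta$. This gives
$$\mathcal G\ge\vartheta|P'|^2+|Q'|^2-\big(|y|^2+\beta^2b^2/\vartheta\big)|v|^2. \tag{2.10}$$

For $X_{kij}$ symmetric and traceless in $i,j$, write $(\operatorname{ct}X)_j=\sum_kX_{kkj}$. If $\xi$ is a unit vector, the traceless symmetric parts of the tensors $e_k\otimes\xi$ have total squared norm $\frac{n+1}2-\frac1n$. Hence
$$|\operatorname{ct}X|^2\le\frac{(n-1)(n+2)}{2n}|X|^2.$$

By (2.1), the Codazzi equation $\operatorname{div}\mathring A=\frac{n-1}n\nabla\vec H$ reads
$$\tfrac{n-1}{\sqrt n}\,v=\operatorname{ct}Q'+(p-y)v+qw,\qquad \tfrac{n-1}{\sqrt n}\,w=\operatorname{ct}P'+\big(\tfrac\beta\vartheta-1\big)\operatorname{ct}(q\cdot v)+pw .$$
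The operator norm of a traceless symmetric matrix is at most $\sqrt{(n-1)/n}$ times its norm. With $c_n=\sqrt{(n+2)/2}$ we obtain
$$(N-|p-y|)|v|\le c_n|Q'|+b|w|,\qquad (N-a)|w|\le c_n|P'|+(\beta/\vartheta-1)b|v| .$$
Eliminating $w$ gives
$$\Xi|v|\le c_n(|Q'|+\tau|P'|)\le c_n(1+\tau^2/\vartheta)^{1/2}\big(\vartheta|P'|^2+|Q'|^2\big)^{1/2}.$$
By (2.9) and (2.10), $\mathcal G$ is at least a positive multiple of $\vartheta|P'|^2+|Q'|^2$. If $P'=Q'=0$, then $v$, $w$, $P$ and $Q$ all vanish. ∎

## 3. The invariant cone

### 3.1 The first condition

Fix a small $\varepsilon>0$, and put $\bar a=\sqrt{a^2+\varepsilon^2}$ and $\bar b=\sqrt{b^2+\varepsilon^2}$. Define
$$f=\bar a^2+\bar b^2+\tfrac14(\bar a+\bar b)=(\bar a+\tfrac18)^2+(\bar b+\tfrac18)^2-\tfrac1{32}.$$
This is a smooth function of $A$ on $\{H>0\}$. Since $\bar a+\bar b\ge(\bar a^2+\bar b^2)^{1/2}$,
$$f\le\tfrac58\ \Rightarrow\ S\le\bar a^2+\bar b^2<0.46,\qquad\qquad f\le0.54\ \Rightarrow\ S<0.385. \tag{3.1}$$
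Also
$$f\ge\phi(S):=S+2\varepsilon^2+\tfrac14\big(\sqrt{S+\varepsilon^2}+\varepsilon\big),\quad\text{with equality if }b=0. \tag{3.2}$$

The cylinder $\mathbb S^{n-1}\times\mathbb R$ has $S=S_c:=\frac1{n-1}$ and $f=f_c:=\phi(S_c)$. Since $\phi$ is increasing, $f\le f_c$ implies $|A|^2\le\frac1{n-1}H^2$.

**Proposition 3.1.** *Let $n\ge4$. Wherever $f\le5/8$ we have $\mathcal Lf\le0$. Equality forces $A^-=0$ and $\nabla A=0$.*

*Proof.* Put $\alpha=1+\frac1{8\bar a}$ and $\beta=1+\frac1{8\bar b}$. We have $\bar a\,\mathcal L\bar a=\frac12\mathcal La^2+|\nabla\bar a|^2$ and $|\nabla\bar a|\le|P|$, and similarly for $\bar b$ and $Q$. So (2.4) and (2.5) give
$$\tfrac12\mathcal Lf\le\tfrac{H^2}n\mathcal R-\mathcal G(1,\alpha p,\beta),\qquad \mathcal R=\alpha(2U+V)+\beta\big(V+W-(1+a^2)b^2\big).$$

*Gradient terms.* We have $|p-\alpha p|\le\frac18$, $(\beta-1)b\le\frac18$ and $\alpha^2a^2+\beta^2b^2\le\frac{21}{32}$. By (2.8) and (3.1), $\tau^2<0.182$, so $\Xi\ge N-0.18$. Therefore
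$$\frac{2\,\Xi^2}{n+2}\ge\frac{2(n-1)}{n+2}\Big(1-\frac{0.18}{\sqrt3}\Big)^2>0.8>1.182\cdot\frac{21}{32},$$
and Lemma 2.1 applies.

*Reaction terms.* In $\mathcal R$, the three fractions in (2.7) carry the weights $\alpha a^2b^2$, $\beta a^2b^2$ and $\beta b^4$. Each weight is at least $\beta b^2\min(a^2,b^2)$, because $\alpha\ge\beta$ if $a\le b$, and $\alpha a^2\ge\beta b^2$ if $a\ge b$. By (2.7), the fractions fall short of their bounds $2,2,\frac32$ by at least $\frac12$ in total. Hence
$$\mathcal R\le b^2\Big[2\alpha a^2+\beta\big(a^2+\tfrac32b^2-\tfrac12\min(a^2,b^2)-1\big)\Big].$$
By (2.6) this also holds when $ab=0$.

With $x=\bar a$ and $s=\bar b$, it follows that $\mathcal R\le b^2E/s$, where
$$E=2xs(x+\tfrac18)+(s+\tfrac18)\big(x^2+\tfrac32s^2-\tfrac12\min(x^2,s^2)-1\big).$$
It remains to show that $E<0$.

If $x\le s$, then
$$\frac{E}{s+1/8}\le 2xs+\tfrac12x^2+\tfrac32s^2-1\le\big(1+\tfrac{\sqrt5}2\big)\cdot0.46-1<0 .$$

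If $x\ge s$, then $s<\frac12$ and
$$E=(3s+\tfrac18)x^2+\tfrac14xs+(s+\tfrac18)(s^2-1),$$
which is increasing in $x$. Cauchy–Schwarz gives $2(x+\frac18)+(s+\frac18)\le\sqrt{105/32}$, so $x\le0.72-s/2$. Substituting,
$$\begin{aligned}E&\le1.75s^3-2.12875s^2+0.6452s-0.0602\\&=(s-0.2)^2(1.75s-1.42875)+0.0037s-0.00305<0. \qquad∎\end{aligned}$$

### 3.2 The second condition

Let $n\ge7$, $r^2=\frac2{n-2}$ and $\sigma_0=\frac{\sqrt n}{n-2}$. For an orthogonal projection $\Pi$ of rank $n-2$, put $\zeta=\sigma_0\mathring\Pi$. This is the value of $p$ on $\mathbb S^{n-2}\times\mathbb R^2$, and $|\zeta|=r$. Define $\psi=\max_\zeta\psi_\zeta$, where
$$\psi_\zeta=S-r^2-(1-\theta)|p-\zeta|^2=b^2+2\langle\zeta,p-\zeta\rangle+\theta|p-\zeta|^2. \tag{3.3}$$

The maximum is attained exactly when $\Pi$ projects onto eigenvectors for $\lambda_3,\dots,\lambda_n$. Then
$$\langle p,\zeta\rangle=r^2-\frac n{n-2}\cdot\frac{\lambda_1+\lambda_2}H\ \ge0 .$$
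It follows that $H^2\psi/n$ is the left side of (C2).

**Proposition 3.2.** *There is $\eta_0>0$ with the following property. Suppose that $f\le\Lambda$ and $-\eta_0\le\psi\le0$ at a point. Choose a maximising $\zeta$ there, and extend it by parallel transport in time and along radial geodesics. Then $\mathcal L\psi_\zeta\le0$ at that point.*

*Proof.* Put $y=\theta p+(1-\theta)\zeta$. By (2.3) and (2.5),
$$\tfrac12\mathcal L\psi_\zeta=\tfrac{H^2}n\mathcal R'-\mathcal G(\theta,y,1),$$
$$\mathcal R'=\sum_I\Big(2\langle p,q^I\rangle\langle y,q^I\rangle+\langle[p,q^I],[y,q^I]\rangle\Big)+V+W-(1+a^2)b^2 .$$
Diagonalise $p$ and $\zeta$ simultaneously, with entries in increasing order, and let $\sigma=p_n-p_1$. Splitting each $q^I$ into its diagonal and off-diagonal parts gives $\mathcal R'\le b^2\max(E_1,E_2)$, where
$$E_1=2a|y|+\tfrac32b^2-1-a^2,\qquad E_2=(1-\theta)\sigma\sigma_0+(1+\theta)\sigma^2+\tfrac32b^2-1-a^2 .$$

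By compactness, it suffices to check the strict inequalities $E_1<0$, $E_2<0$, $\Xi>0$ and (2.9) when $\psi=0$. In that case (3.3) gives
$$(1-\theta)|p-\zeta|^2=S-r^2,\qquad |p-y|^2=(1-\theta)(S-r^2),\qquad |y|^2=r^2-\theta b^2,\qquad b^2\le2r^2. \tag{3.4}$$

*Step 1: $E_1<0$.* We have $E_1\le r^2+(\frac32-\theta)b^2-1$, which is negative by (3.1).

*Step 2: $E_2<0$ for $n\ge8$.* Since $\sigma\le\sqrt2\,a$ and $\sigma_0\le\sqrt8/6$,
$$E_2\le\tfrac23(1-\theta)a+(1+2\theta)a^2+\tfrac32b^2-1 .$$
The right side is affine in $\theta\in[0,\frac12]$. At the two endpoints it is at most $\frac23\sqrt S+\frac32S-1$ and $\frac13\sqrt S+2S-1$ respectively. Both are negative for $S\le0.385$.

*Step 3: $E_2<0$ for $n=7$.* Here $\theta=\frac12$, $r^2=\frac25$ and $\sigma_0^2=\frac7{25}$. Let $k=(p-\zeta)/\sigma_0$. This diagonal matrix is traceless, and $|k|^2\le\frac37$ by (3.1) and (3.4).

Put $\ell=k_1+k_2$ and $d=k_7-k_1$. Then
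$$\sigma=\sigma_0(1+d),\qquad b^2=\sigma_0^2\big(2\ell-\tfrac12|k|^2\big),\qquad 1+a^2=\sigma_0^2\big(5-2\ell+|k|^2\big).$$
In particular $d\ge-1$ and $\ell\ge0$. With $t=\frac72+\frac32d$ we get
$$E_2/\sigma_0^2=td+5\ell-\tfrac74|k|^2-3 .$$

For traceless $k$, Cauchy–Schwarz gives $(\sum c_ik_i)^2\le\big(\sum c_i^2-\frac17(\sum c_i)^2\big)|k|^2$. Hence
$$d\le d+0.7\ell\le\sqrt{1.3}\,|k|<\tfrac34,$$
so $2\le t\le\frac{37}8$. Using the same inequality again,
$$td+5\ell=tk_7+(5-t)k_1+5k_2\le\big(t^2+(5-t)^2+\tfrac{75}7\big)^{1/2}|k|\le5.7\,|k| .$$
For $|k|^2\le\frac37$ we have $5.7|k|-\frac74|k|^2<2.99$. So $E_2<0$.

*Step 4: $b<\frac12$ for $n=7$.* Suppose $b\ge\frac12$. Then $f\le\frac58$ gives $a\le0.4$. So $|p-\zeta|\ge r-a\ge0.23$, and $S\ge0.426$ by (3.4).

Also $|p-\zeta|^2\le0.12$, so $a\ge0.28$. Hence $(a+b)^2=S+2ab\ge0.706$, and $f\ge0.426+0.21>\frac58$. This is a contradiction.

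*Step 5: the gradient terms.* Use (2.8), (3.1), (3.4) and Step 4. For $n\le13$ we have $\theta=\frac12$, so $|y|^2+b^2/\theta=r^2+\frac32b^2$. For $n\ge14$ we have $\theta=3r^2$, so $b^2/\theta\le\frac23$, and $N-a\ge2.98$. We obtain the following upper bounds, and from them the last two columns.

$$\begin{array}{c|cccc|cc}
n&|p-y|&(\tfrac1\theta-1)b\tau&\tau^2/\theta&|y|^2+b^2/\theta&\text{left of (2.9)}&\text{right of (2.9)}\\\hline
7&0.174&0.145&0.17&0.775&\ge1.00&\le0.91\\
8&0.161&0.15&0.12&0.912&\ge1.08&\le1.03\\
9&0.223&0.15&0.12&0.864&\ge1.09&\le0.97\\
10\text{–}13&0.44&0.15&0.12&0.828&\ge0.96&\le0.93\\
\ge14&0.621&0.224&0.08&0.834&\ge0.95&\le0.91
\end{array}$$

In the last two rows we use that $2(N-c)^2/(n+2)$ increases with $n$ for fixed $0<c<N$. In every row $\Xi>0$. ∎

### 3.3 Consequences

**Theorem 2 implies Theorem 1.** We have $a+b\le\sqrt{2S}$. The quantity $S+\frac14\sqrt{2S}$ is less than $0.624$ for $S\le\frac25$, and less than $0.538$ for $S\le\frac13$. This gives (C1). For $n\ge7$, (3.3) gives $\psi\le S-r^2<0$, which is (C2).

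**The cone is strictly larger.** For $n\ge7$, the same argument shows that the open conditions (C1) and (C2) hold on all of $\{S=r^2\}$, except at $\mathbb S^{n-2}\times\mathbb R^2$.

For $n\ge14$, take $b=0$, $\lambda_1=\dots=\lambda_{n-1}$ and $a^2=0.38$. Then (C1) holds, and
$$\psi/r^2=3(a^2-r^2)-2(1-3r^2)(1-a/N)<0 .$$

Now fix $F_0$ as in Theorem 2. Choose $\varepsilon$ so small that $f_c<\Lambda$ and $f<\Lambda$ on $F_0$. If $n\ge7$, choose $\eta\in(0,\eta_0)$ such that $2\eta<r^2-S_c$ and $\psi\le-\eta$ on $F_0$. Let
$$\mathcal K=\{H>0,\ f\le\Lambda,\ \psi\le-\eta\}.$$
For $n\le6$, all conditions on $\psi$ are omitted, here and below.

**Lemma 3.3.**

*(a) A closed smooth flow that starts in $\mathcal K\cap\{f<\Lambda\}$ stays there.*

*(b) Consider a smooth flow in $\mathcal K$ on $\Omega\times(t_1,t_2]$, with $\Omega$ connected. Suppose that $f$ attains its supremum at an interior point at time $t_2$. Then the final slice is locally a round $\mathbb S^n$ or $\mathbb S^{n-1}\times\mathbb R$. In particular, $\sup f\le f_c$.*

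*Proof.* (a) While $H>0$, Propositions 3.1 and 3.2 and the maximum principle preserve the bounds on $f$ and $\psi$. By (3.1), the function $Z=\frac3{2n}H^2-|A|^2$ is then comparable to $H^2$ and to $|A|^2$. By (F1),
$$\Box Z\ge\tfrac12|\nabla A|^2-CZ^2. \tag{3.5}$$
So $\min Z$ cannot reach zero in finite time, and $H$ stays positive.

(b) By the strong maximum principle, $f$ is constant. By Proposition 3.1, $A^-=0$ and $\nabla A=0$. So the slice is a hypersurface with parallel second fundamental form, and is locally $\mathbb S^k\times\mathbb R^{n-k}$.

If $k\le n-2$, then $S\ge\frac2{n-2}$ and $\lambda_1+\lambda_2=0$. This contradicts (3.1) for $n\le6$, and it contradicts $\psi<0$ for $n\ge7$. ∎

## 4. The flow with surgery

We write $g$ for the induced metric and $\tilde g=H^2g$ for its scale-invariant version.

### 4.1 Necks and caps

A *$\delta$-neck of radius $\rho$* is an embedding $\Psi:\mathbb S^{n-1}\times[-\delta^{-1},\delta^{-1}]\to M$ such that, after a rigid motion,
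$$\rho^{-1}F\circ\Psi(\omega,z)=(\omega,z,0)+u(\omega,z),\qquad\|u\|_{C^{\lfloor1/\delta\rfloor}}\le\delta .$$
Its *core* is $\{|z|\le10\}$ and its *central sphere* is $\{z=0\}$. Points of the central sphere are called *centres*.

Let $\varphi(s)=0$ for $s\le0$, and let $\varphi''(s)=2e^{-1/s}$ for $s>0$. The hypersurface
$$\{(x,s)\in\mathbb R^n\times\mathbb R:|x|^2+\varphi(s)=1\}$$
is a smooth convex capped cylinder, whose tip is at some $s<3$.

Put $R=\sqrt{1-\varphi}$. The ratio of the principal curvature along the profile to the other principal curvatures is
$$\kappa=\frac{\varphi''/2+R'^2}{1+R'^2},$$
which lies in $(0,1]$ for $s>0$. On this hypersurface
$$S=\frac{n(\kappa^2+n-1)}{(\kappa+n-1)^2}-1. \tag{4.1}$$
Hence $f<f_c$ for $s>0$.

Fix a small $s_0>0$, and a cutoff $\chi(s)$ equal to $1$ for $s\le s_0$ and to $0$ for $s\ge2s_0$. *Surgery* on a neck removes $\{|z|<8\}$. On the side $z<0$ it attaches the *cap*
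$$\rho\,\big[(R(s)\omega,z,0)+\chi(s)u(\omega,z)\big],\qquad s=z+8\ge0 .$$
The other side is treated symmetrically.

**Lemma 4.1.** *If $s_0$ and then $\delta$ are small enough, the following hold, with $C_0=C_0(n)\ge1$.*

*(a) At each point of a cap, either $f<f_c$, or $f$ is at most its old value at the point with the same coordinates $(\omega,z)$.*

*(b) The caps lie in $\mathcal K\cap\{f<\Lambda\}$ and satisfy $|\nabla^kA|\le C_0H^{k+1}$ for $k=1,2$. On a cap, $H$ is within a factor $C_0$ of its value at any point of the old core. A cap has $\tilde g$-diameter at most $C_0$, and $S=0$ at its tip.*

*(c) Surgery reduces the volume by at least $\rho^n/C_0$.*

*Proof.* As $\delta\to0$, the rescaled caps converge smoothly to the model. This gives (c). It also gives (b), since $\psi\le S-r^2$. It gives $f<f_c$ on $\{s\ge s_0\}$ as well.

It remains to prove (a) for $0\le s\le s_0$. Since $\varphi''$ is increasing, $\varphi+\varphi'\le2s_0\varphi''$ there. So the 2-jet of the rescaled immersion changes by $\frac12\varphi''\,(J+O(s_0))$. Here $J$ is the jet whose only nonzero entry is the $zz$-derivative $(-\omega,0,0)$.

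The function $f$ depends smoothly on the 2-jet. By (3.2) and (4.1), its derivative in the direction $J$ is negative at the cylinder. So $f$ does not increase if $s_0$ and $\delta$ are small. ∎

A *$\delta$-flow* is a finite sequence of closed smooth mean curvature flows on consecutive time intervals, starting from $F_0$. Between two intervals, one performs surgery on finitely many $\delta$-necks with disjoint cores, and then discards some components. By Lemmas 3.3 and 4.1, every $\delta$-flow stays in $\mathcal K$.

### 4.2 Estimates for all $\delta$-flows

**Lemma 4.2.** *There is $C=C(F_0)$ such that every $\delta$-flow satisfies*
$$|\nabla A|\le CH^2,\qquad|\nabla^2A|+|\nabla_tA|\le CH^3 .$$

*Proof.* We follow [11]. Combine (3.5) with
$$\Box|\nabla A|^2\le-2|\nabla^2A|^2+CZ|\nabla A|^2.$$
Convexity of $(T,Z)\mapsto|T|^2/Z$ gives
$$\Box\frac{|\nabla A|^2}Z\le C|\nabla A|^2-\frac{|\nabla A|^4}{2Z^2}.$$
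So $Y=|\nabla A|^2/Z^2$ satisfies
$$\Box Y-2\langle\nabla\log Z,\nabla Y\rangle\le ZY(C-Y/2).$$
Since $Y$ is bounded initially and on every new cap, it is bounded at all times.

Now let $Y_1=|\nabla A|^2/H^4$ and $Y_2=|\nabla^2A|^2/H^6$. The bound just proved, the evolution equations and Young's inequality give
$$\Box Y_1\le H^2(C-Y_2),\qquad \Box Y_2\le CH^2(1+Y_2).$$
Hence $Y_3=Y_2+(C+1)Y_1$ satisfies $\Box Y_3\le H^2(C'-Y_3)$, and is bounded in the same way. The equation for $A$ then bounds $\nabla_tA$. ∎

From now on $\delta$ is fixed and small.

Call $(x,t)$ *$d$-clean* if every point of the $g(t)$-ball of radius $d/H(x,t)$ about $x$ can be followed back to time $t-d^2/H(x,t)^2$ without arriving in a newly attached cap.

Let $d$ be small. By Lemma 4.2, the functions $\log H$, $S$ and $f$ stay within $Cd$ of their values at $(x,t)$ along these backward trajectories, up to any arrival in a cap. In particular, the trajectories do not reach $t=0$ if $H(x,t)$ is large.

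If $(x_j,t_j)$ are $d$-clean and $H(x_j,t_j)\to\infty$, interior estimates show that the rescaled neighbourhoods subconverge smoothly to a flow in $\mathcal K$.

**Lemma 4.3.** *There is $d>0$ with the following property. Suppose that $H(x,t)$ is large, and that $S\ge S_c/2$ on the $\tilde g(t)$-ball of radius $2C_0+1$ about $x$. Then $(x,t)$ is $d$-clean. In particular, this applies to points of large curvature in the core of a $\delta$-neck.*

*Proof.* Otherwise a point $x'$ at $\tilde g$-distance at most $1$ from $x$ belongs to a cap $D$ attached at a time $t'\ge t-d^2/H(x,t)^2$. On $D$, the mean curvature at time $t'$ is comparable to $H(x,t)$.

Take $d$ small. By Lemma 4.2, as long as $D$ is untouched during $[t',t]$, it has $\tilde g$-diameter at most $2C_0$, and $S<S_c/2$ at its tip. So $D$ cannot meet the core of a $\delta$-neck, since that neck would contain the tip. Thus no later surgery touches $D$ before time $t$.

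The cap is not discarded either, because it contains $x'$. Its tip at time $t$ contradicts the hypothesis. ∎

**Proposition 4.4.** *If $(x_j,t_j)$ are points in $\delta$-flows with $H(x_j,t_j)\to\infty$, then $\limsup f(x_j,t_j)\le f_c$.*

*Proof.* Let $f^*$ be the supremum of $\limsup f(x_j,t_j)$ over all such sequences. By a diagonal argument, some sequence has $f(x_j,t_j)\to f^*$. Suppose that $f^*>f_c$.

We may assume that these points are $d$-clean for a fixed $d>0$. Indeed, if no subsequence is, then there are points in newly attached caps with $H\to\infty$ and $f\to f^*$. By Lemma 4.1(a), the corresponding points just before surgery also have $H\to\infty$ and $f\to f^*$. They lie in cores of $\delta$-necks, so they are clean by Lemma 4.3.

The limit flow has $f\le f^*$ everywhere, with equality at the base point. This contradicts Lemma 3.3(b). ∎

**Lemma 4.5.** *Suppose that $H(x_j,t_j)\to\infty$, and that $S\to S_c$ uniformly on $\tilde g(t_j)$-balls of every fixed radius about $x_j$. Then $x_j$ is a centre of a $\frac\delta2$-neck for large $j$.*

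*Proof.* By Lemma 4.3, points at bounded $\tilde g$-distance from $x_j$ are eventually $d$-clean. The limit flows at such points have $f\le f_c$ by Proposition 4.4. They have $f=f_c$ at the final time by (3.2). By Lemma 3.3(b), their final slices are pieces of round cylinders. So the rescaled slices, based at $x_j$, subconverge smoothly to $\mathbb S^{n-1}\times\mathbb R$. ∎

### 4.3 Decomposition at a surgery time

Consider a $\delta$-flow with $H\le H_*$, whose last smooth interval begins with $\max H\le H_*/2$ and ends with $\max H=H_*$. By Lemma 4.2, this interval has length at least $cH_*^{-2}$.

In the final slice, choose a maximal family of $\delta$-necks with disjoint cores. The family is finite, because the radii are bounded below. Cut the slice along all the central spheres, and call the resulting compact connected manifolds *pieces*.

For a piece $X$, let $\hat X$ be the closed submanifold it would become after surgery on the necks bounding it. Call $X$ *high* if it contains a point with $H\ge H_*/(2C_0)$.

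**Lemma 4.6.** *If a piece $X$ contains a centre of a $\frac\delta2$-neck of radius $\rho$, then $\operatorname{diam}X\le200\rho$ and $\hat X$ is diffeomorphic to $\mathbb S^n$.*

*Proof.* Shifting $z$ by $\pm30$ gives two $\delta$-necks. By maximality, the core of each meets a core from the family.

Two $\delta$-necks with intersecting cores have almost the same radius. On any fixed bounded range of $z$, their parametrisations differ by a map $C^1$-close to an isometry of the cylinder.

So $X$ is the part of the $\frac\delta2$-neck between two consecutive central spheres. These are $C^1$-close to cross-sections in $\{|z|\le51\}$ that are at least $19$ apart.

Hence $\hat X$ is $C^1$-close to a convex, doubly capped cylinder. Nearest-point projection onto that hypersurface is a covering of $\mathbb S^n$, and so a diffeomorphism. ∎

**Proposition 4.7.** *There is $L=L(F_0,\delta)$ such that, if $H_*\ge L$, every high piece $X$ has $\operatorname{diam}X\le L/H_*$ and $\hat X$ is diffeomorphic to $\mathbb S^n$.*

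Diameters here are measured in the slice.

*Proof.* Suppose that $X_j$ is a counterexample for $L=j$. By Lemma 4.6, for large $j$ the piece $X_j$ contains no centre of a $\frac\delta2$-neck.

Choose $x_j\in X_j$ with $H\ge H_*/(2C_0)$, and rescale by $H_*$. The flows have bounded curvature on a fixed backward time interval. So they subconverge smoothly to a complete connected flow, with final slice $(M_\infty,x_\infty)$. The limit has $H>0$ by Lemma 4.2, and $f\le f_c$ by Proposition 4.4.

If $f=f_c$ somewhere on $M_\infty$, then $M_\infty$ is a round cylinder by Lemma 3.3(b). Then $x_j$ is eventually a centre of a $\frac\delta2$-neck, which we have excluded. So $f<f_c$ on $M_\infty$. After passing to a subsequence, one of two cases occurs.

*Case 1: the rescaled diameters of $X_j$ are bounded.* Then $f<f_c$ on $X_j$ for large $j$. By Lemma 4.1(a), the same holds on $\hat X_j$. By (F1), $\hat X_j$ is diffeomorphic to $\mathbb S^n$. So $X_j$ is not a counterexample.

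*Case 2: the rescaled diameters tend to infinity.* Then $M_\infty$ is noncompact. By (F3) it has nonnegative sectional curvature. We claim that $S\to S_c$ at infinity in $M_\infty$.

Let $y_i\to\infty$, and rescale $M_\infty$ by $H(y_i)$. By Lemma 4.2, the immersions subconverge in $C^3$ on a ball of fixed radius about $y_i$. By (F4), the pointed Gromov–Hausdorff limit is a metric cone or splits off a line.

In either case the base point lies on a flat totally geodesic sector or strip. So some sectional curvature of the limit vanishes there. By (F3), $S(y_i)\to S_c$, which proves the claim.

Lemma 4.2 gives $1/H\le C(1+d(x_\infty,\cdot))$ on $M_\infty$. So $\tilde g$ is complete, and $\tilde g$-balls of fixed radius go to infinity with their centres.

Since $X_j$ is connected, we can choose $y_j\in X_j$ whose rescaled distance from $x_j$ tends to infinity as slowly as we like. For a slow enough choice, the points $y_j$ satisfy the hypotheses of Lemma 4.5. They are then centres of $\frac\delta2$-necks, a contradiction. ∎

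### 4.4 Proof of Theorem 2

Let $H_*\ge\max\{L,\,2\max_{F_0}H\}$. A closed smooth flow becomes singular in finite time, and $|A|\le H$ in $\mathcal K$. So $\max H$ reaches $H_*$.

At that time, decompose the slice as in Section 4.3. Perform surgery on every neck of the family that bounds a high piece, and discard $\hat X$ for every high piece $X$. These components are spheres by Proposition 4.7.

The diameter bound and $|\nabla(1/H)|\le C$ show that $H\ge H_*/\Theta$ at all affected points. The remaining pieces have $H<H_*/(2C_0)$, including on their boundary spheres. By Lemma 4.1(b), $\max H\le H_*/2$ after surgery. Now restart the flow and repeat.

Each surgery removes volume at least $cH_*^{-n}$, by Lemma 4.1(c). So does discarding a component that was not cut, because $|A|\le H_*$ on it. The smooth flow decreases volume. So the process ends after finitely many steps, with nothing left.

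Each surgery cuts an embedded $\mathbb S^{n-1}\times[-8,8]$ and attaches two standard discs using its parametrisation. Undoing it either forms a connected sum of two components, or adds a summand $\mathbb S^{n-1}\times\mathbb S^1$ or $\mathbb S^{n-1}\tilde\times\,\mathbb S^1$. All discarded components are standard spheres, so $M$ has the stated form. ∎

## 5. Loss of quadratic pinching

### 5.1 Proof of Theorem 3

Since $nc-1>\frac13$, we can choose $a,b>0$ with
$$a^2+b^2=nc-1,\qquad 3a^2+b^2>1.$$
Let $\nu,\nu'$ be an orthonormal basis of $\mathbb R^2$, and let $E_{ij}$ be the matrix units. Let $A_0$ be the tensor with $\vec H=\nu$ and
$$p=\tfrac a{\sqrt2}(E_{11}-E_{22}),\qquad q=\tfrac b{\sqrt2}(E_{12}+E_{21})\,\nu'. \tag{5.1}$$
Then $U=0$, $V=2a^2b^2$ and $W=b^4$. Perturbing $a$ and $b$, we may assume that $h_{jj}\ne c$ for all $j$.

On the graph of $u:\mathbb R^n\to\mathbb R^2$, write
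$$Z_c=cH^2-|A|^2=G(Du,D^2u).$$
The function $G$ is smooth, and even in its first argument. At $(0,A_0)$ it vanishes, and its derivative in the direction $T\otimes\nu$ of the second argument is $2\sum_j(c-h_{jj})T_{jj}$.

*Step 1: a local example.* The operator $\sum_j(c-h_{jj})\partial_j^2$ maps homogeneous quartics onto homogeneous quadratics, because its adjoint is multiplication by a nonzero polynomial. So for each $\gamma>0$ there is a homogeneous quartic $u_4$ such that the graph of
$$u_0=\tfrac12A_0(x,x)+u_4\,\nu$$
has $Z_c=\gamma|x|^2+O(|x|^4)$.

At the origin, $\nabla A=0$. By (2.2), any smooth flow whose initial data contain this germ satisfies, at the origin and at $t=0$,
$$Z_c=0,\qquad\partial_tZ_c=2n\gamma-\frac2{n^2}\,b^2(3a^2+b^2-1).$$
Fix $\gamma$ so small that $\partial_tZ_c<0$.

*Step 2: gaining room away from the origin.* Let $\xi:\mathbb R\to\mathbb R$ be smooth, even and zero near $0$, with $0\le\xi''\le1$, and with $\xi''=1$ outside $(-1,1)$. Put $e_j=\operatorname{sign}(c-h_{jj})$ and
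$$u_1=u_0+\mu\varrho^2\sum_je_j\,\xi(x_j/\varrho)\,\nu .$$
We have $|Du_1-Du_0|\le\mu|x|$, and $G$ is even in $Du$. So for small $\mu>0$, on a small ball independent of $\varrho$, the graph of $u_1$ satisfies
$$Z_c\ge\tfrac\gamma2|x|^2-C\mu|x|^2+c_1\mu\sum_j\xi''(x_j/\varrho),\qquad c_1>0 .$$
Fix $\mu$ with $C\mu\le\gamma/4$. Then $Z_c>0$ for $x\ne0$ in this ball.

For $|x|\ge\sqrt n\,\varrho$, at least one of the numbers $\xi''(x_j/\varrho)$ equals $1$. So the tensors
$$T(x)=A_0+\mu\operatorname{diag}\big(e_j\,\xi''(x_j/\varrho)\big)\otimes\nu$$
lie in a compact subset, independent of $\varrho$, of the convex cone
$$\Gamma=\{T:\operatorname{tr}T\in\mathbb R_{>0}\,\nu,\ |T|^2<c\,|\operatorname{tr}T|^2\}.$$

*Step 3: closing up.* Near its lowest point, the unit sphere centred at $\nu$ is the graph of $u_2=(1-\sqrt{1-|x|^2})\,\nu$. Choose a logarithmic cutoff $s(x)\in[0,1]$ with $s=0$ for $|x|\le\sqrt n\,\varrho$, with $s=1$ for $|x|\ge\sqrt\varrho$, and with
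$$|x||Ds|+|x|^2|D^2s|\le C/|\log\varrho| .$$
Put $u=(1-s)u_1+su_2$. On the transition annulus, as $\varrho\to0$,
$$Du=o(1),\qquad D^2u=(1-s)T(x)+s\operatorname{Id}\otimes\nu+o(1).$$
Since $\Gamma$ is convex and contains $\operatorname{Id}\otimes\nu$, we have $Z_c>0$ there for small $\varrho$.

We obtain an embedded sphere with $Z_c>0$ except at the origin, where it has the germ of Step 1. Its flow has $Z_c<0$ somewhere at a small positive time.

*Step 4: strict pinching.* Add to $u$ a small positive multiple of $|x|^2\nu$, cut off away from the origin. This increases $Z_c$ near the origin, because $\sum_j(c-h_{jj})=nc-1>0$. So now $Z_c>0$ everywhere. By continuous dependence on the initial data, $Z_c$ still becomes negative. ∎

### 5.2 The limit of the method

If the gradient terms are dropped, the evolution of $A$ becomes an ODE. This reaction ODE preserves the form (5.1). By (2.4) and (2.5), after a change of time it reads
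$$a'=2ab^2,\qquad b'=b(a^2+b^2-1).$$

The quantity $K=(1+a^2-b^2)/a$ is constant along solutions. If initially $a=b>\frac12$, then $0<K<2$. So $b^2\ge1-K^2/4>0$ throughout, and $a\to\infty$.

Therefore, if $m\ge2$ and $c>\frac3{2n}$, no set that is invariant under the reaction ODE and contains $\{|A|^2<cH^2\}$ can satisfy a bound $|A|\le CH$. So an argument like that of Section 3 cannot raise the constant $\frac7{5n}$ beyond $\frac3{2n}$.

We have $\frac1{n-2}>\frac3{2n}$ for $3\le n\le5$, with equality for $n=6$. Dimension six is thus the only remaining one in which such an argument might reach $\frac1{n-2}$. We leave that case open.

## References

1. B. Andrews and C. Baker, *Mean curvature flow of pinched submanifolds to spheres*, J. Differential Geom. 85 (2010).
2. C. Baker and H. T. Nguyen, *Codimension two surfaces pinched by normal curvature evolving by mean curvature flow*, Ann. Inst. H. Poincaré Anal. Non Linéaire 34 (2017).
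3. B.-Y. Chen, *Some pinching and classification theorems for minimal submanifolds*, Arch. Math. 60 (1993).
4. T.-K. A. Chow, *Tensorial pinching by deforming curvature cones in higher codimension mean curvature flow*, arXiv:2610.25610.
5. R. Hamilton, *Four-manifolds with positive isotropic curvature*, Comm. Anal. Geom. 5 (1997).
6. R. Haslhofer and B. Kleiner, *Mean curvature flow with surgery*, Duke Math. J. 166 (2017).
7. G. Huisken and C. Sinestrari, *Mean curvature flow with surgeries of two-convex hypersurfaces*, Invent. Math. 175 (2009).
8. B. Kleiner and J. Lott, *Notes on Perelman's papers*, Geom. Topol. 12 (2008).
9. A.-M. Li and J.-M. Li, *An intrinsic rigidity theorem for minimal submanifolds in a sphere*, Arch. Math. 58 (1992).
10. S. Lynch, *The planarity estimate in dimensions five and six*, arXiv:2609.39330.
11. S. Lynch and H. T. Nguyen, *High codimension mean curvature flow with surgery*, arXiv:2004.07163.
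12. K. Naff, *A planarity estimate for pinched solutions of mean curvature flow*, Duke Math. J. 171 (2022).
13. B. White, *The nature of singularities in mean curvature flow of mean-convex sets*, J. Amer. Math. Soc. 16 (2003).
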